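# Shapes of periodic flats are dense in a single Hecke orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the period lattices of the compact maximal flats of an irreducible higher rank locally symmetric space are dense, up to scaling, in the space of all lattices. This holds for every non-compact space of finite volume, and for every compact congruence space. The Hecke translates of one generic flat already suffice. We also prove that in every number field of unit rank at least two, the unit lattices of the suborders of any given order have dense shapes.

## 1. Introduction

For a real vector space $\mathfrak a$ of dimension $r$, let $X(\mathfrak a)\cong \mathrm{SL}_r(\mathbb R)/\mathrm{SL}_r(\mathbb Z)$ be the space of lattices in $\mathfrak a$ up to scaling. The class $[\Lambda]$ of a lattice is its *shape*.

Let $G$ be a connected semisimple Lie group with trivial centre, no compact factors and real rank $r\ge2$. Let $\Gamma<G$ be an irreducible lattice. Let $A=\exp\mathfrak a$ be a maximal connected split torus and $MA$ its centralizer, with $M$ compact. Write $\mathrm{Log}:MA\to\mathfrak a$ for the projection. The group $A$ acts on $\Gamma\backslash G/M$, and the periods of the point $\Gamma hM$ are
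$$\mathrm{Per}(h)=\mathrm{Log}(h^{-1}\Gamma h\cap MA).$$
The orbit is a *periodic flat* if $\mathrm{Per}(h)$ is a lattice in $\mathfrak a$. This lattice is the higher rank analogue of the length of a primitive closed geodesic. Which shapes does it take?

### Previous results

For $\mathrm{SL}_3(\mathbb Z)$, the period lattices are the unit lattices of totally real cubic orders. Cusick [Cu] and David–Shapira [DS] found curves in the closure of their shapes. Motivated by questions of Margulis and Gromov, David and Shapira conjectured that the shapes are dense. Dang, Gargava and Li proved this in [DGL1], and recently extended it to $\mathrm{PGL}_n(\mathbb Z)$ for all $n\geq 4$ [DGL2]. To my knowledge, density was not known in any other commensurability class, and in particular for no cocompact lattice.

The proof in [DGL1] varies the field in a family with explicit units. Its authors remark that for a fixed order $\mathcal O$, and the suborders $\mathbb Z+n\mathcal O$ that they use, density seems to be a difficult problem in $p$-adic Diophantine approximation.

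### New results

By Margulis' arithmeticity theorem [Ma], there are a number field $k$ and an absolutely simple adjoint $k$-group $\mathbf H$ with the following property. For $\mathbf G=\mathrm{Res}_{k/\mathbb Q}\mathbf H$ we have $\mathbf G(\mathbb R)^0=G\times(\text{compact})$, and $\Gamma$ is the isomorphic projection of an arithmetic subgroup of $\mathbf G(\mathbb Q)\cap\mathbf G(\mathbb R)^0$. We identify $\Gamma$ with that subgroup.

Let $\pi:\widetilde{\mathbf G}\to\mathbf G$ be the simply connected cover. We call $\Gamma$ *congruence* if it contains the image of a congruence subgroup of $\widetilde{\mathbf G}(\mathbb Q)$. We call a periodic flat *generic* if every element of infinite order in $h^{-1}\Gamma h\cap MA$ is regular, that is, its centralizer in $\mathrm{Lie}(G)$ is a Cartan subalgebra.

**Theorem A.** *Generic periodic flats exist. Let $\Gamma hM$ lie on one, and put*
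$$\mathcal S=\{[\mathrm{Per}(gh)]: g\in\mathrm{Comm}_G(\Gamma)\}.$$
*Then $\mathcal S$ is dense in $X(\mathfrak a)$ in each of the following cases:*

*(a) $\Gamma$ is congruence;*

*(b) the congruence kernel of $\widetilde{\mathbf G}$ is finite and central.*

*For arbitrary $\Gamma$, the closure of $\mathcal S$ has non-empty interior.*

Condition (b) holds for all non-uniform $\Gamma$, by work of Raghunathan and others, and for many cocompact ones. It is conjectured to hold always; see [PR10].

**Theorem B.** *Let $K$ be a number field of unit rank $r\ge2$, and let $\mathcal O$ be an order in $K$. As $\mathcal O'$ runs over the suborders of $\mathcal O$, the shapes of the logarithmic unit lattices of $\mathcal O'$ are dense in $\mathrm{SL}_r(\mathbb R)/\mathrm{SL}_r(\mathbb Z)$.*

There is no assumption on the signature or the Galois group, and neither Leopoldt's conjecture nor GRH is used. For totally real $K$, this recovers the density theorems of [DGL1, DGL2] from any single field. One cannot in general restrict to the orders $\mathbb Z+n\mathcal O$: if $\mathcal O$ is the maximal order of a cyclic cubic field, their unit lattices are all hexagonal.

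### Method

We start from the idea of Miller [Mi], which extends that of Lafont–McReynolds [LM]. Conjugate a hyperbolic element by elements of the commensurator supported at split primes. The power that returns to $\Gamma$ is then determined by congruences, and different primes combine by the Chinese remainder theorem. Miller thereby prescribes lengths of primitive geodesics up to a common uncontrolled factor.

We apply this to a whole flat. Using Kummer theory, we realize almost all Hecke neighbours, at a large prime $\ell$, of one period lattice. The uncontrolled factor is now a sublattice depending on $\ell$. Its shape might lie so far out in the cusp that the Hecke neighbours do not equidistribute.

The main new step, Proposition 6, removes this obstacle. It shows that congruences at one fixed finite set of primes bring *every* sublattice back to one fixed compact set. The proof combines $p$-adic linear forms in logarithms with the topological Tverberg theorem. The use of covers by short subspaces is inspired by McMullen [Mc].

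### Three cited theorems

**Linear forms in $p$-adic logarithms** (Yu [Yu]). Let $\beta_1,\dots,\beta_n$ be units of a number field and $\mathfrak p$ a prime ideal. There is a constant $C$ such that
$$\mathrm{ord}_{\mathfrak p}(\beta_1^{b_1}\cdots\beta_n^{b_n}-1)\le C\log(2+|b|)$$
for all $b\in\mathbb Z^n$ for which the product is not $1$.

**Topological Tverberg theorem** [BSS]. Let $t$ be prime. For every continuous map from a simplex with $(t-1)(D+1)+1$ vertices to $\mathbb R^D$, there are $t$ pairwise disjoint faces whose images have a common point.

**Equidistribution of Hecke points** [COU]. For a prime $\ell$, the *$\ell$-neighbours* of $\Lambda$ are the lattices $\ell\Lambda\subset\Lambda'\subset\Lambda$ with $[\Lambda':\ell\Lambda]=\ell$. For $f\in C_c^\infty(X(\mathbb R^r))$, let $T_\ell f([\Lambda])$ be the average of $f$ over their shapes. Then $T_\ell f\to\int f$ pointwise as $\ell\to\infty$.

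Since $T_\ell$ commutes with $\mathrm{SL}_r(\mathbb R)$, the functions $T_\ell f$ are equicontinuous. So the convergence is uniform on compact sets.

## 2. A density theorem for congruence subgroups

Let $U$ be a finitely generated abelian group of rank $r\ge2$, and let $L$ be a finite Galois extension of $\mathbb Q$. Put $\mathcal E=\mathcal O_L^\times$. Let $\alpha_1,\dots,\alpha_m:U\to\mathcal E$ be homomorphisms with trivial common kernel. Put $V=U\otimes\mathbb Q$ and $Z_i=\ker(\alpha_i\otimes\mathbb Q)\subset V$. We assume:

$(*)$ *There is $\eta\in V$, lying in no $Z_i$ that is different from $V$, such that $\bigcap_i(\mathbb Q\eta+Z_i)=\mathbb Q\eta$.*

This is automatic if some $Z_i$ is zero.

A *split prime* is an odd rational prime that splits completely in $L$. A prime $\mathfrak p$ of $L$ above a split prime $p$ gives an embedding $L\subset\mathbb Q_p$. For $k\ge1$ put
$$U(i,\mathfrak p,k)=\{u\in U:\alpha_i(u)\equiv1\bmod \mathfrak p^k\}.$$
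Its index divides $(p-1)p^{k-1}$. Let $\Sigma$ be a finite set of primes. A subgroup is *$\Sigma$-admissible* if it is a finite intersection $\bigcap_jU(i_j,\mathfrak p_j,k_j)$, where the $\mathfrak p_j$ lie above distinct split primes outside $\Sigma$.

**Theorem C.** *Assume $(*)$. For every finite $\Sigma$ and every finite index subgroup $U'\subset U$, the shapes of the $\Sigma$-admissible subgroups contained in $U'$ are dense in $X(V\otimes\mathbb R)$.*

Sections 2–6 prove this theorem.

**Reduction.** Choose $\mathfrak q_1,\dots,\mathfrak q_m$ above distinct split primes outside $\Sigma$. Replace $U$ by $\bigcap_iU(i,\mathfrak q_i,1)$, intersect $U'$ with it, and add these primes to $\Sigma$. A root of unity congruent to $1$ modulo $\mathfrak q_i$ is trivial. So each $\alpha_i(U)$ is now torsion-free, and hence so is $U$. Discard the trivial $\alpha_i$.

From now on $U=\mathbb Z^r$, written additively and given the Euclidean norm. Every $Z_i$ is a proper subspace, $\ker\alpha_i=U\cap Z_i$, and $\bigcap_i Z_i=0$. Fix surjections $\mathrm{pr}_i:U\to\mathbb Z^{n_i}$ with kernel $\ker\alpha_i$.

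We need two consequences of $(*)$.

**Lemma 1.** *There are $\mu_i\ge0$ with $\sum\mu_i=1$, and $\delta>0$, such that every subspace $0\ne W\subsetneq V$ satisfies*
$$\sum_{i:\,W\not\subset Z_i}\mu_i\ \ge\ \frac{\dim W}{r}+\delta .$$

*Proof.* Given an ordering of the indices, intersect $V$ successively with the $Z_i$, and let $d_i$ be the drop in dimension caused by $Z_i$. Then $\sum d_i=r$. Let $\mu_i$ be the average of $d_i/r$ over all orderings.

Put $d=\dim W$ and $J=\{i:W\subset Z_i\}$. Put $V_1=\bigcap_{i\in J}Z_i$ and $V_2=\bigcap_{i\notin J}Z_i$, an empty intersection being $V$. Deleting the indices outside $J$ can only increase the drops at the indices in $J$. So for every ordering,
$$\sum_{i\in J}d_i\le r-\dim V_1\le r-d.$$
It suffices to find one ordering with $\sum_{i\in J}d_i<r-d$, for then $\delta=1/(r\cdot m!)$ works.

Put $J$ last, so that $\sum_{i\in J}d_i=\dim V_2$. Suppose this equals $r-d$. Since $V_1\cap V_2=0$, we get $V=V_1\oplus V_2$ with both summands proper. Write $\eta=\eta_1+\eta_2$ accordingly. For each $i$, one of $\eta_1,\eta_2$ lies in $Z_i$, so both lie in $\mathbb Q\eta+Z_i$. By $(*)$ both lie in $\mathbb Q\eta$, so one of them is zero. Then $\eta$ lies in $V_1$ or $V_2$, and hence in some $Z_i$. This contradicts $(*)$. ∎

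For a prime $\ell$, let $\bar Z_i$ be the image of $\ker\alpha_i$ in $U/\ell U$. Call a line $Y\subset U/\ell U$ *good* if $\bigcap_i(Y+\bar Z_i)=Y$.

**Lemma 2.** *The proportion of good lines is $1-O(1/\ell)$.*

*Proof.* Consider the linear map
$$(x,c_1,\dots,c_m)\mapsto(\mathrm{pr}_i(x)-c_i\,\mathrm{pr}_i(y))_i,$$
whose matrix entries are integer polynomials in the vector $y$. Its kernel always contains $(y,1,\dots,1)$. By $(*)$, the kernel over $\mathbb Q$ is one-dimensional for $y=\eta$. So some minor $Q(y)$ of size $r+m-1$ is a non-zero polynomial.

If $0\neq y\in\mathbb F_\ell^r$ and $Q(y)\ne0$, then the kernel over $\mathbb F_\ell$ is spanned by $(y,1,\dots,1)$, and so $\mathbb F_\ell y$ is good. For large $\ell$, the polynomial $Q$ has $O(\ell^{r-1})$ zeros in $\mathbb F_\ell^r$. ∎

## 3. Two applications of Chebotarev's theorem

In this section $\ell$ is an odd prime, unramified in $L$, and sufficiently large in terms of $U$, $L$ and the $\alpha_i$.

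**Lemma 3.** *Let $\chi:U\to\mathbb Z/\ell$ be a non-zero homomorphism that vanishes on $\ker\alpha_i$. Above infinitely many split primes there is a $\mathfrak p$ such that $U(i,\mathfrak p,1)$ is the intersection of $\ker\chi$ with a subgroup of index prime to $\ell$.*

*Proof.* Put $B=\alpha_i(U)$, $\zeta=\zeta_\ell$ and $F=L(\zeta)$. We may assume that $\mathcal E/B$ has no $\ell$-torsion, so that $B/B^\ell$ embeds in $L^\times/L^{\times\ell}$.

We claim that $B/B^\ell\times\langle\zeta\rangle$ embeds in $F^\times/F^{\times\ell}$. Suppose that $b\zeta^a$ is an $\ell$-th power in $F$. Taking norms to $L$ shows that $b^{\ell-1}$, and hence $b$, is an $\ell$-th power in $L$. Then $\zeta^a\in F^{\times\ell}$. This forces $\ell\mid a$, because the ramification index of $\ell$ in $F$ is $\ell-1$. The claim follows.

The field $F'=F(\mathcal E^{1/\ell},\zeta_{\ell^2})$ is Galois over $\mathbb Q$. By Kummer theory, some $\sigma\in\mathrm{Gal}(F'/F)$ moves $\zeta_{\ell^2}$ and multiplies $\alpha_i(u)^{1/\ell}$ by $\zeta^{\chi(u)}$ for all $u$. By Chebotarev's theorem, infinitely many primes of $F'$ have Frobenius $\sigma$ over $\mathbb Q$. Let $\mathfrak p$ and $p$ lie below one of them.

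Then $p$ is split, $\ell$ divides $p-1$ exactly once, and $\alpha_i(u)$ is an $\ell$-th power modulo $\mathfrak p$ if and only if $\chi(u)=0$. So the $\ell$-primary component of the map $U\to\mathbb F_p^\times$ has kernel $\ker\chi$. The kernel of the complementary component has index prime to $\ell$. ∎

The next lemma is a variant of Chevalley's theorem on units [Ch]. The lower bound required of $\ell$ does not depend on $N$ or $\Sigma'$.

**Lemma 4.** *For every $N$ prime to $\ell$ and every finite set of primes $\Sigma'$, the group $NU$ contains a $\Sigma'$-admissible subgroup whose index in $U$ is prime to $\ell$.*

*Proof.* Let $\omega$ be the number of roots of unity in $L$. The $\alpha_i$ give an injection $\iota:U\to(\mathcal E/\text{torsion})^m$. Let $e$ be the order of the torsion subgroup of its cokernel. We may assume $\ell\nmid\omega e$.

Put $n=\omega eN$, $F=L(\zeta_n)$ and $F'=F(\mathcal E^{1/n})$. The field $F'$ is Galois over $\mathbb Q$ and unramified at $\ell$. So each $\sigma\in\mathrm{Gal}(F'/F)$ extends to an automorphism of $F'(\zeta_\ell)$ that moves $\zeta_\ell$.

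For each pair $(i,\sigma)$, choose a prime of $F'(\zeta_\ell)$ with this extension as its Frobenius over $\mathbb Q$. Let $\mathfrak p_{i,\sigma}$ be the prime of $L$ below it. The underlying rational primes are split and are not $1$ modulo $\ell$. We take them distinct and outside $\Sigma'$. Then $\bigcap_{i,\sigma}U(i,\mathfrak p_{i,\sigma},1)$ is $\Sigma'$-admissible and has index prime to $\ell$.

Let $u$ lie in this subgroup. Every $\sigma$ fixes the $n$-th roots of $\alpha_i(u)$, so $\alpha_i(u)\in F^{\times n}$.

The kernel of $L^\times/L^{\times n}\to F^\times/F^{\times n}$ is $H^1(\mathrm{Gal}(F/L),\langle\zeta_n\rangle)$. It is killed by $n$. By Sah's lemma it is also killed by $a-1$ whenever $\zeta_n\mapsto\zeta_n^a$ belongs to $\mathrm{Gal}(F/L)$. The greatest common divisor of these integers is the number of $n$-th roots of unity in $L$, which divides $\omega$.

Hence $\alpha_i(u)^\omega\in\mathcal E^n$ for all $i$. So $\iota(u)=eNy$ for some $y$. The class of $y$ in the cokernel is torsion, so $ey\in\iota(U)$. Therefore $u\in NU$. ∎

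## 4. Approximation at many primes

Suppose we are given homomorphisms $\varphi_p:\mathbb Z^n\to\mathbb Z_p$. Put
$$a_p(v)=-\log|\varphi_p(v)|_p\in[0,\infty].$$
For a subgroup $H\subset \mathbb Z^n$, a finite set of primes $S$, and $x\in\mathbb R_{\ge0}^S$, put
$$a_p(H)=\min_{v\in H}a_p(v),\qquad H(x)=\{v\in H:a_p(v)\ge x_p\text{ for all }p\in S\}.$$
The closure of $\varphi_p(H)$ is an ideal of $\mathbb Z_p$, and the conditions at different primes define subgroups of coprime index. Hence
$$0\le\log[H:H(x)]-\sum_{p\in S}(x_p-a_p(H))^+\le\sum_{p\in S}\log p,\tag{1}$$
where $z^+=\max(z,0)$. We will also use that every non-zero subgroup of $\mathbb Z^n$ has covolume at least $1$ in its real span.

Now let $P$ be an infinite set of primes. Assume that for each $p\in P$ there is a constant $C_p$ with
$$a_p(v)\le C_p\log(2+|v|)\qquad(0\ne v\in\mathbb Z^n).\tag{2}$$
No uniformity in $p$ is assumed.

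Fix $c>0$. A *test family* is a family $(v_j)_{j\in E}$ of non-zero vectors of $\mathbb Z^n$, indexed by a finite set $E\subset\mathbb N$, with $|v_j|\le\exp(2^j)$. Put
$$R_j=\{p\in P:a_p(v_j)\ge c2^j\}.$$

**Lemma 5.** *For every $\varepsilon>0$ there are a finitely supported probability measure $w$ on $P$ and a constant $B$ such that*
$$\sum_{j\in E}w(R_j)\le\varepsilon|I|+B\tag{3}$$
*for every test family and every interval of integers $I\supset E$.*

*Proof.* Call $w$ a *$(d,\varepsilon)$-measure* if, for some $B$, inequality (3) holds for all test families whose span has dimension at most $d$. We show by induction on $d$ that, for every $\varepsilon$, every infinite subset of $P$ carries a $(d,\varepsilon)$-measure. The case $d=0$ is trivial, and the case $d=n$ is the lemma.

Assume the claim for $d-1$. Put $\varepsilon'=\varepsilon^2/4$ and fix an integer $t\ge1/\varepsilon'$. An average of $(d-1,\varepsilon')$-measures is again one. By averaging measures with disjoint supports, we can make all atoms as small as we like.

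Choose successively $(d-1,\varepsilon')$-measures $w_1,\dots,w_t$ on the given infinite set, with constants $B_1,\dots,B_t$, as follows. After choosing $w_a$, fix a positive integer $N_a\ge B_a/\varepsilon'$ and put $Q_a=d\,2^{2N_a+1}/c$. For every $b>a$, require all atoms of $w_b$ to have mass at most $\varepsilon'/Q_a$. Let $w=\frac1t\sum_a w_a$, and let $S$ be its support.

Take a non-empty test family with span $W$ of dimension at most $d$. Put $H=W\cap\mathbb Z^n$ and $j_0=\min E$. By (2),
$$a_p(H)\le a_p(v_{j_0})\le2C_p2^{j_0}.$$
So there is an integer $j_1\geq 0$, independent of the family, such that
$$a_p(H)\le c2^{j-1}\qquad(p\in S,\ j\ge j_0+j_1).\tag{4}$$

Fix $a<b$ and an interval $J=[j,j+N_a)$ with $j\ge j_0+j_1$. Call $p\in S$ *exceptional* if the vectors $v_h$ with $h\in E\cap J$ and $p\in R_h$ span a space of dimension $d$.

*There are at most $Q_a$ exceptional primes.* To see this, take $d$ independent vectors $v_h$ with indices in $J$, and suppose that $s$ primes of $S$ lie in all the corresponding sets $R_h$. By (1) and (4), these vectors generate a subgroup of $H$ of index at least $\exp(sc2^{j-1})$. By Hadamard's inequality, the index is at most $\exp(d2^{j+N_a})$. So $s\le d2^{N_a+1}/c$. There are at most $2^{N_a}$ choices of the indices, which gives the bound.

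For a non-exceptional $p$, the subfamily indexed by $\{h\in E\cap J:p\in R_h\}$ spans a space of dimension at most $d-1$, so the defining property of $w_a$ applies to it. The exceptional primes have $w_b$-mass at most $\varepsilon'$. Therefore
$$\sum_{h\in E\cap J}w_a(R_h)w_b(R_h)=\sum_pw_b(p)\sum_{\substack{h\in E\cap J\\ p\in R_h}}w_a(R_h)\le(\varepsilon'N_a+B_a)+\varepsilon'N_a\le3\varepsilon'N_a.$$

All but at most $j_1$ elements of $E$ are covered by at most $|I|/N_a+1$ such intervals $J$. Sum over these intervals and over the pairs $a\neq b$, and bound the terms with $a=b$ trivially. This gives
$$\sum_{h\in E}w(R_h)^2\le(1/t+3\varepsilon')|I|+O(1)\le\varepsilon^2|I|+O(1),$$
with a constant independent of the family and of $I$. Finally, the inequality $z\le\varepsilon/2+z^2/(2\varepsilon)$ gives (3). ∎

## 5. Uniform return from the cusp

We return to the setting of Section 2. Divide the split primes outside $\Sigma$ into infinite disjoint sets $P_1,\dots,P_m$. Fix a prime $\mathfrak p$ above each such $p$. For $p\in P_i$ define
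$$\varphi_p(u)=\log_p\big(\alpha_i(u)^{p-1}\big)\in p\mathbb Z_p,$$
using the $p$-adic logarithm. Then
$$a_p(u)=\mathrm{ord}_{\mathfrak p}(\alpha_i(u)^{p-1}-1)\log p.$$
For $u\in U(i,\mathfrak p,1)$, this equals $\mathrm{ord}_{\mathfrak p}(\alpha_i(u)-1)\log p$. The map $\varphi_p$ factors through $\mathrm{pr}_i$. By Yu's theorem, the induced map on $\mathbb Z^{n_i}$ satisfies (2).

**Proposition 6.** *There are finite sets $S_i\subset P_i$ and a compact set $\Omega\subset X(\mathbb R^r)$ with the following property. Put $S=\bigcup_i S_i$. For every finite index subgroup $\Lambda\subset U$ there is $x\in\mathbb R^S_{\ge0}$ with $[\Lambda(x)]\in\Omega$.*

*Proof.* Take $\mu_i$ and $\delta$ from Lemma 1, and put
$$c=\frac{\delta}{8rm},\qquad\varepsilon=\frac1{16rm^2}.$$
Apply Lemma 5 to $\mathbb Z^{n_i}$ and $P_i$ with these constants. This gives a measure $w_i$, whose support we call $S_i$. Put $q=\prod_{p\in S}p$. Let $\Omega$ be the set of shapes whose successive minima satisfy $\lambda_{d+1}\le q^2\lambda_d$ for $1\le d<r$. It is compact by Mahler's criterion.

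Suppose that, for some $\Lambda$, no $[\Lambda(x)]$ lies in $\Omega$. We will contradict Lemma 5. Implied constants may depend on $\Lambda$ and $S$, but not on $x$, $y$, $W$ or $T$ below.

**Step 1: a cover of the parameter space.** For each $x$, choose $d$ with $\lambda_{d+1}(\Lambda(x))>q^2\lambda_d(\Lambda(x))$. Let $W(x)\subset V$ be the $d$-dimensional space spanned by the vectors of $\Lambda(x)$ of length at most $\lambda_d(\Lambda(x))$.

We claim that if $\|x-x'\|_\infty<1$ and $\dim W(x)=\dim W(x')=d$, then $W(x)=W(x')$. Since $\log p>1$ for $p\in S$, we have $q\Lambda(x)\subset\Lambda(x')$ and $q\Lambda(x')\subset\Lambda(x)$. Let $v\in\Lambda(x')$ have length at most $\lambda_d(\Lambda(x'))$. Then $qv\in\Lambda(x)$ has length at most $q^2\lambda_d(\Lambda(x))<\lambda_{d+1}(\Lambda(x))$. So $v\in W(x)$, which proves the claim.

Let $O_W$ be the union of the open sup-norm balls of radius $1/2$ around the points $x$ with $W(x)=W$. These sets cover $\mathbb R_{\ge0}^S$. By the claim, $O_W$ and $O_{W'}$ are disjoint when $W\neq W'$ have the same dimension.

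If $W=W(x)$ has dimension $d$, Minkowski's second theorem gives
$$\mathrm{covol}(W\cap\Lambda(x))\le\lambda_1\cdots\lambda_d\le(\lambda_1\cdots\lambda_r)^{d/r}\ll\mathrm{covol}(\Lambda(x))^{d/r}.$$
Apply (1) to $H=W\cap\Lambda$ and to $\Lambda$, and then move $x$ by at most $1/2$. We obtain
$$\log\mathrm{covol}(H)+\sum_{p\in S}(y_p-a_p(H))^+\le\frac dr\sum_{p\in S}y_p+O(1)\qquad(y\in O_W).\tag{5}$$

**Step 2: one set of the cover meets many disjoint faces.** Fix a prime $t$ so large that $\nu=(t-1)(2r-1)+1$ satisfies $\nu w_i(p)\ge1$ for all $i$ and all $p\in S_i$. Take a simplex with $\nu$ vertices. For each $i$, label every vertex $b$ with a prime $p_i(b)\in S_i$, using each $p$ at most $2\nu w_i(p)$ times.

Let $T$ be large. Map the simplex affinely to $\mathbb R^S_{\ge0}$ by
$$b\mapsto T\sum_i\mu_i\,e_{p_i(b)},$$
where the $e_p$ are the coordinate vectors. Every point $y$ of the image satisfies $\sum_{p\in S_i}y_p=\mu_iT$.

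Cover the image by finitely many of the sets $O_W$, and number them by distinct integers $n(W)$. Take a subordinate partition of unity $\rho_W$, and define
$$\Phi(y)=\Big(\sum_{\dim W=d}\rho_W(y),\ \sum_{\dim W=d}n(W)\rho_W(y)\Big)_{1\le d<r}\in\mathbb R^{2r-2}.$$
Each sum has at most one non-zero term. For some $d$ the first entry is positive, and then the ratio of the two entries determines $W$. So each fibre of $\Phi$ lies in a single $O_W$.

By the topological Tverberg theorem, there are $t$ disjoint faces whose images in $\mathbb R^S_{\ge0}$ all meet the same $O_W$. Since $\nu\le2rt$, at least $t/2\ge\nu/(4r)$ of these faces have at most $4r$ vertices. Call them *small*.

**Step 3: a vector that is small at many primes.** For this $W$, put $H=W\cap\Lambda$, $d=\dim W$ and $\mathcal I=\{i:W\not\subset Z_i\}$. Let $y\in O_W$ lie in the image of a small face. By (5) and Lemma 1, for large $T$,
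$$\sum_{i\in\mathcal I}\sum_{p\in S_i}\min(y_p,a_p(H))\ \ge\ T\sum_{i\in\mathcal I}\mu_i-\frac drT-O(1)\ \ge\ \frac{\delta T}2.$$
The point $y$ has at most $4rm$ non-zero coordinates. So there are a vertex $b$ of the face and an index $i\in\mathcal I$ with $a_{p_i(b)}(H)\ge cT$.

The small faces are disjoint. Hence one index $i\in\mathcal I$ occurs in this way for at least $\nu/(4rm)$ vertices. By the choice of labels,
$$w_i\{p:a_p(H)\ge cT\}\ge\frac1{8rm}.$$

Inequality (5) also gives $\mathrm{covol}(H)\ll e^{(1-1/r)T}$. All successive minima of $H$ are at least $1$, so $W$ is spanned by vectors of $H$ of length $\ll e^{(1-1/r)T}$. One of these vectors is not in $Z_i$. Let $v\in\mathbb Z^{n_i}$ be its image under $\mathrm{pr}_i$. For every sufficiently large $T$, we have thus found $i$ and $v$ with
$$0<|v|\le e^T,\qquad w_i\{p:a_p(v)\ge cT\}\ge\frac1{8rm}.\tag{6}$$

**Step 4: the contradiction.** Apply (6) with $T=2^j$, for all $j$ in an interval $I$ of large integers. Sorting the resulting vectors by $i$ gives $m$ test families. By (3),
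$$\frac{|I|}{8rm}\le m\varepsilon|I|+O(1)=\frac{|I|}{16rm}+O(1).$$
This is false when $I$ is long enough. ∎

## 6. Proof of Theorem C

Fix $S$ and $\Omega$ from Proposition 6, and fix $N_0$ with $N_0U\subset U'$. Let $O\subset X(\mathbb R^r)$ be non-empty and open.

By Hecke equidistribution there is $\kappa>0$ such that, for all large $\ell$ and all $[\Lambda]\in\Omega$, a proportion at least $\kappa$ of the $\ell$-neighbours of $\Lambda$ have shape in $O$. Fix such an $\ell$, large enough that:

- Lemmas 3 and 4 apply;
- the proportion of lines that are not good is less than $\kappa$ (Lemma 2);
- $\ell\nmid N_0\prod_{p\in S}p(p-1)$.

For each of the finitely many pairs $(i,\chi)$ as in Lemma 3, choose a prime $\mathfrak p_{i,\chi}$ given by that lemma. Choose them above distinct rational primes outside $\Sigma\cup S$. Then
$$U(i,\mathfrak p_{i,\chi},1)=\ker\chi\cap B_{i,\chi},$$
where $B_{i,\chi}$ has index prime to $\ell$. Choose a multiple $N$ of $N_0$, prime to $\ell$, such that $NU\subset B_{i,\chi}$ for all pairs.

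By Lemma 4, there is a $\Sigma$-admissible $\Lambda_0\subset NU$, of index prime to $\ell$, defined using none of the primes in $S$ or below the $\mathfrak p_{i,\chi}$. Apply Proposition 6 to
$$\Lambda=\Lambda_0\cap\bigcap_i\bigcap_{p\in S_i}U(i,\mathfrak p,1).$$
With $k_p=\max(1,\lceil x_p/\log p\rceil)$, we obtain
$$\Lambda_1=\Lambda(x)=\Lambda_0\cap\bigcap_i\bigcap_{p\in S_i}U(i,\mathfrak p,k_p),\qquad[\Lambda_1]\in\Omega.$$

The index of $\Lambda_1$ is prime to $\ell$, so $\Lambda_1/\ell\Lambda_1=U/\ell U$. The $\ell$-neighbours of $\Lambda_1$ are therefore the groups
$$\Lambda_Y=\{u\in\Lambda_1:u\bmod\ell U\in Y\},$$
where $Y$ runs over the lines in $U/\ell U$. By the choice of $\ell$, some good line $Y$ has $[\Lambda_Y]\in O$.

As $Y$ is good, it is the common kernel in $U/\ell U$ of the characters $\chi$, over all pairs $(i,\chi)$ with $\chi(Y)=0$. Since $\Lambda_1\subset B_{i,\chi}$ for all pairs,
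$$\Lambda_Y=\Lambda_1\cap\bigcap_{(i,\chi):\,\chi(Y)=0}U(i,\mathfrak p_{i,\chi},1).$$
So $\Lambda_Y$ is $\Sigma$-admissible, lies in $U'$, and has shape in $O$. ∎

## 7. Proof of Theorem B

Let $L\subset\mathbb C$ be a Galois closure of $K$, and let $U=\mathcal O^\times/\{\pm1\}$. For distinct embeddings $\sigma,\tau:K\to L$, put $\alpha_{\sigma\tau}(u)=\sigma(u)/\tau(u)$. These characters have trivial common kernel.

Finitely many conditions $\sigma_j(z)\equiv\tau_j(z)\bmod\mathfrak p_j^{k_j}$ on $z\in\mathcal O$ define a suborder $\mathcal O'$. The inverse of an algebraic unit $u$ lies in $\mathbb Z[u]$, so $\mathcal O'^\times=\mathcal O'\cap\mathcal O^\times$. Hence every admissible subgroup has the form $\mathcal O'^\times/\{\pm1\}$. By Theorem C, it remains to check $(*)$.

We write $\mathcal E\otimes\mathbb R$ additively. The linear form $l_\sigma=\log|\sigma(\cdot)|$ on $V\otimes\mathbb R$ depends only on the archimedean place of $\sigma$. There are $r+1\ge3$ places. By Dirichlet's theorem, the product formula is the only linear relation among their forms. In particular, a non-zero multiple of $l_\sigma-l_\tau\neq 0$ determines the unordered pair of places.

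**Claim.** *If $\sigma,\tau,\rho$ belong to three distinct places, then $\alpha_{\tau\sigma}(\eta)\wedge\alpha_{\tau\rho}(\eta)$ is not identically zero on $V$.*

Suppose it is. Put $a=l_\tau-l_\sigma$ and $b=l_\tau-l_\rho$. Contracting the wedge product with the linear form $\log|\cdot|$ gives
$$b(\eta)\,\alpha_{\tau\sigma}(\eta)=a(\eta)\,\alpha_{\tau\rho}(\eta)\qquad(\eta\in V\otimes\mathbb R).$$
The forms $a$ and $b$ are independent. So there is $e\in\mathcal E\otimes\mathbb R$ with $\alpha_{\tau\sigma}=a\cdot e$ and $\alpha_{\tau\rho}=b\cdot e$. For $g\in\mathrm{Gal}(L/\mathbb Q)$, applying $\log|g(\cdot)|$ gives a real number $t_g$ with
$$l_{g\tau}-l_{g\sigma}=t_ga,\qquad l_{g\tau}-l_{g\rho}=t_gb.$$
Three embeddings cannot share a place, so $t_g\ne0$. The first equation shows that the place of $g\tau$ is that of $\tau$ or $\sigma$. The second shows that it is that of $\tau$ or $\rho$. Choosing $g$ with $g\tau=\sigma$ gives a contradiction. This proves the claim.

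Choose $\eta\in V$ outside all the proper kernels $Z_{\sigma\tau}$, and such that all the wedge products in the claim are non-zero. These are finitely many non-empty Zariski open conditions.

Let $x\in\bigcap(\mathbb Q\eta+Z_{\sigma\tau})$. Fix one embedding for each place. For any two of these embeddings, $\alpha_{\sigma\tau}(x)=c_{\sigma\tau}\alpha_{\sigma\tau}(\eta)$ for a unique $c_{\sigma\tau}=c_{\tau\sigma}\in\mathbb Q$. We have $\alpha_{\sigma\rho}=\alpha_{\tau\rho}-\alpha_{\tau\sigma}$, and $\alpha_{\tau\rho}(\eta)$, $\alpha_{\tau\sigma}(\eta)$ are independent. Hence $c_{\sigma\rho}=c_{\tau\rho}=c_{\tau\sigma}$ for every triple.

So all these constants equal one number $c$. Then all the forms $l_\sigma$ agree at $x-c\eta$, which forces $x=c\eta$. This proves $(*)$, and with it Theorem B. ∎

## 8. Proof of Theorem A

### Existence of generic flats

We use a theorem of Prasad and Rapinchuk ([PR01]; see also [PR09, §3]). Given maximal tori of $\mathbf H$ over finitely many completions of $k$, there is a maximal $k$-torus $\mathbf T_0$ that is conjugate to them over those completions and has no proper non-trivial $k$-subtorus.

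Prescribe a maximally split torus at each archimedean place, and an anisotropic torus at one finite place. Then $\mathbf T_0$ is $k$-anisotropic, so its arithmetic subgroups are cocompact in $\mathbf T_0(k\otimes\mathbb R)$. This gives a periodic flat, whose stabilizer is commensurable with those subgroups.

An element of infinite order in $\mathbf T_0(k)$ generates a Zariski dense subgroup of $\mathbf T_0$, so it is regular. An element with a regular power is regular. Hence the flat is generic.

### The torus of a generic flat

Now take any generic periodic flat. After conjugating $A$ and $M$, we may assume $h=1$. For $g\in\pi(\widetilde{\mathbf G}(\mathbb Q))$, let $D_g$ be the group of elements of $g\Gamma g^{-1}$ that project into $MA$. Such a $g$ projects into $\mathrm{Comm}_G(\Gamma)$, and $\mathrm{Per}(g^{-1})=\mathrm{Log}\,D_g$. All the groups $D_g$ are commensurable with $D_1$.

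An element of infinite order in $D_1$ is regular semisimple in $G$. By Galois conjugation it is regular semisimple in $\mathbf G$. Fix such an element $u_0$. Let $\mathbf S$ be the identity component of the Zariski closure of $\langle u_0\rangle$, and let $\mathbf T$ be the centralizer of the torus $\mathbf S$. Centralizers of tori are connected, and $\mathbf S$ contains a regular element. So $\mathbf T$ is a maximal $\mathbb Q$-torus. As $A$ centralizes $u_0$, we have $A\subset\mathbf T(\mathbb R)$.

The commutator subgroup of $D_g$ projects to a discrete subgroup of $M$, so it is finite. Hence each element of $D_g$ commutes with a power of $u_0$, and therefore with $\mathbf S$. Conversely, $\mathbf T$ centralizes $A$. Thus
$$D_g=\mathbf T(\mathbb Q)\cap g\Gamma g^{-1}.\tag{7}$$

Choose a $\Gamma$-invariant lattice in the rational Lie algebra of $\mathbf G$. Let $K_p\subset\mathbf G(\mathbb Q_p)$ be the stabilizer of its $p$-adic completion. Put
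$$\Gamma^+=\mathbf G(\mathbb Q)\cap\prod_pK_p,\qquad U=\mathbf T(\mathbb Q)\cap\Gamma^+.$$
Then $D_1$ has finite index in $U$, and $\mathrm{Log}$ identifies $U\otimes\mathbb R$ with $\mathfrak a$.

Let $L$ be a Galois splitting field of $\mathbf T$. The roots $\alpha$ of $\mathbf T$ map $U$ to $\mathcal O_L^\times$, since their values are eigenvalues of automorphisms of a lattice. They have trivial common kernel, since $\mathbf G$ is adjoint. By genericity, each root is injective on $U\otimes\mathbb Q$. So $(*)$ holds.

By Theorem C, cases (a) and (b) of Theorem A follow from the next proposition.

### Realizing admissible subgroups

**Proposition 7.** *In cases (a) and (b), there are a finite set $\Sigma$ and a finite index subgroup $U'\subset U$ such that every $\Sigma$-admissible subgroup contained in $U'$ equals $D_g$ for some $g\in\pi(\widetilde{\mathbf G}(\mathbb Q))$.*

*Proof.* Let $\widehat G$ be the completion of $\widetilde{\mathbf G}(\mathbb Q)$ in the congruence topology in case (a), and in the arithmetic topology in case (b). By strong approximation, there is a continuous open surjection $\theta:\widehat G\to\widetilde{\mathbf G}(\mathbb A_f)$. Its kernel $C$ is central, of finite order $n$, and is trivial in case (a).

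In both cases there is a compact open subgroup $\Delta\subset\widehat G$ such that $\Delta_0=\Delta\cap\widetilde{\mathbf G}(\mathbb Q)$ satisfies $\pi(\Delta_0)\subset\Gamma$. Since $\Delta_0$ is dense in $\Delta$, we have $\pi\theta(\Delta)\subset\prod_p K_p$. The group $\pi(\Delta_0)$ is arithmetic, so $U'=U\cap\pi(\Delta_0)$ has finite index in $U$.

Fix root homomorphisms $x_\alpha:\mathbb G_a\to\widetilde{\mathbf G}$ over $L$. Choose $\Sigma$, containing the prime divisors of $n$, so that the following hold for every split $p\notin\Sigma$, every embedding $L\subset\mathbb Q_p$ and every root $\alpha$:

1. $x_\alpha(\mathbb Z_p)\subset\theta(\Delta)$.
2. If $\pi(x_\alpha(z))\in K_p$, then $z\in\mathbb Z_p$.
3. An element of $\mathbf T(\mathbb Q_p)$ whose root values are all units lies in $K_p$.

Each condition excludes only finitely many primes. For 1, the map $x_\alpha$ is polynomial and $\theta(\Delta)$ is open. For 2, some matrix entry of $\mathrm{Ad}\,x_\alpha(z)$ is a non-constant polynomial in $z$. For 3, the projections onto the weight spaces are integral at almost all primes.

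Let $\Lambda=\bigcap_jU(\alpha_j,\mathfrak p_j,k_j)\subset U'$ be $\Sigma$-admissible. Put
$$\mathcal N=\prod_jx_{\alpha_j}(\mathbb Q_{p_j})\subset\widetilde{\mathbf G}(\mathbb A_f),\qquad\mathcal N_0=\prod_jx_{\alpha_j}(\mathbb Z_{p_j}),\qquad\xi=\big(x_{\alpha_j}(p_j^{-k_j})\big)_j\in\mathcal N.$$

*A section over $\mathcal N$.* The group $\mathcal N$ is abelian and uniquely divisible. So the commutator pairing $\mathcal N\times\mathcal N\to C$ is trivial, and $\theta^{-1}(\mathcal N)$ is abelian. For $y\in\mathcal N$, let $s(y)$ be the $n$-th power of any lift of the $n$-th root of $y$. This is a well-defined homomorphic section of $\theta$ over $\mathcal N$. It commutes with conjugation by any element of $\widehat G$ whose image normalizes $\mathcal N$. Also $s(\mathcal N_0)\subset\Delta$, because $\mathcal N_0$ is $n$-divisible and its elements have lifts in $\Delta$.

By density, choose $\tilde g\in\widetilde{\mathbf G}(\mathbb Q)\cap s(\xi)\Delta$, and put $g=\pi(\tilde g)$. For $u\in\mathbf T(\mathbb Q)$ put
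$$y_u=\big(x_{\alpha_j}((\alpha_j(u)-1)p_j^{-k_j})\big)_j\in\mathcal N,$$
so that $\pi(\xi)^{-1}u\,\pi(\xi)=\pi(y_u)\,u$.

*Proof that $D_g\subset\Lambda$.* Let $u\in D_g$. By (7), $u\in\mathbf T(\mathbb Q)$. Since $g\in\pi(\xi)\prod_pK_p$, we have $\pi(y_u)u\in\prod_pK_p$. So $u\in K_p$ for every $p$ other than the $p_j$. At $p_j$, the element $u$ is conjugate to an element of $K_{p_j}$, so its root values are units. By 3, $u\in K_{p_j}$. Thus $u\in U$, and 2 gives $\alpha_j(u)\equiv1\bmod\mathfrak p_j^{k_j}$. Hence $u\in\Lambda$.

*Proof that $\Lambda\subset D_g$.* Let $u\in\Lambda$. Then $y_u\in\mathcal N_0$. Since $u\in U'$, it has a lift $\tilde u\in\Delta_0$, and
$$s(\xi)^{-1}\,\tilde u\,s(\xi)=s(y_u)\,\tilde u\in\Delta.$$
Hence $\tilde g^{-1}\tilde u\tilde g\in\Delta_0$, and so $g^{-1}ug\in\Gamma$. By (7), $u\in D_g$. ∎

### Arbitrary lattices

The lattice $\Gamma^+\cap\mathbf G(\mathbb R)^0$ is congruence and contains $\Gamma$ with some finite index $N$. It has the same commensurator, and our flat is generic for it. By case (a), the corresponding period lattices have dense shapes. Each of them contains the corresponding period lattice for $\Gamma$ with index at most $N$.

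Let $\mathcal Y\subset\mathrm{SL}_r(\mathbb R)$ be the preimage of $\overline{\mathcal S}$. Choose $b_1,\dots,b_s\in\mathrm{SL}_r(\mathbb R)$ such that the $b_j\mathbb Z^r$ are the rescaled sublattices of $\mathbb Z^r$ of index at most $N$. The set $\bigcup_j\mathcal Yb_j^{-1}$ is closed and dense, so it is all of $\mathrm{SL}_r(\mathbb R)$. Hence $\mathcal Y$ has non-empty interior. This completes the proof of Theorem A. ∎
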